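\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\lra{\longrightarrow}
\def\lr#1{\langle#1\rangle}
\def\ov#1{\overline{#1}}
\def\wh#1{\widehat{#1}}
\def\wt#1{\widetilde{#1}}
\def\sf#1{\textsf{#1}}
\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\ka{\kappa}
\def\om{\omega}\def\si{\sigma}
\def\De{\Delta}\def\Ga{\Gamma}\def\La{\Lambda}\def\Si{\Sigma}\def\Om{\Omega}
\def\C{\mathbb C}\def\F{\mathbb F}\def\P{\mathbb P}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cJ{\mathcal J}
\def\cN{\mathcal N}\def\cZ{\mathcal Z}\def\fM{\mathfrak M}
\def\GW{\mathrm{GW}}\def\QH{\mathrm{QH}}\def\ev{\mathrm{ev}}
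\def\id{\mathrm{id}}\def\Nil{\mathrm{Nil}}\def\pt{\mathrm{pt}}
\def\dbar{\bar\partial}\def\eset{\emptyset}

\begin{document}

\title{Quantum Cohomology and the Topology of Real Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The mod~2 quantum cohomology of a semi-positive symplectic manifold controls the fixed
locus of each of its anti-symplectic involutions.
If this algebra is a field, then every nonempty fixed locus has the mod~2 cohomology ring
of the ambient manifold with the degrees halved.
If it has no nilpotents, then every nonempty fixed locus is connected, and its cohomology
ring is a subquotient of the ambient one with the degrees halved.
In general, this algebra bounds the Betti numbers of the fixed locus from both sides.
The proofs rest on equivariant lifts of Ruan-Tian classes, which we construct in
all genera and dimensions, with real marked points allowed and with no orientability assumption.
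\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

\noindent
Ruan and Tian \cite{RT,RT2} obtained the \sf{Gromov-Witten} (or \sf{GW-}) \sf{invariants} of
a semi-positive symplectic manifold by counting solutions of an inhomogeneous
Cauchy-Riemann equation. They showed that the genus~0 counts deform the cup product
into an associative \sf{quantum product}.
Signed counts of curves preserved by an anti-symplectic involution
were defined in genus~0 in~\cite{Wel} and in all genera in~\cite{GZ}.
The latter were recast in the language of Ruan and Tian in~\cite{Z}.
In these constructions the fixed locus of the involution is part of the input.
The present paper goes in the opposite direction: we use real Ruan-Tian perturbations
to determine the topology of the fixed locus from counts of curves.\\

\noindent
By a \sf{real symplectic manifold} we mean a compact connected symplectic manifold $(X,\om)$
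with an involution~$\phi$ satisfying $\phi^*\om=-\om$.
Its \sf{real locus}~$X^{\phi}$ is the fixed set of~$\phi$, a Lagrangian submanifold.
Homology and cohomology are taken with coefficients in $\F=\Z/2\Z$ unless stated otherwise.
We write $b_j$ and~$b$ for the individual and total Betti numbers over~$\F$.
The Smith-Thom inequality states that $b(X^{\phi})\le b(X)$.
It gives no lower bound and does not compare the individual Betti numbers.
On the other hand, the standard conjugations on projective spaces, Grassmannians, and
toric manifolds admit ring isomorphisms
\begin{equation}\label{BH_e}
\ka\colon H^{2*}(X)\stackrel{\approx}{\lra} H^*(X^{\phi})
\end{equation}
that halve the degrees.
This phenomenon goes back to \cite{BH,Du} and is formalized by the notion of
\sf{conjugation space} of~\cite{HHP}, recalled in Section~\ref{Smith_subs}.
It is usually established by means of cells, cycles~\cite{vH}, or torus actions
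compatible with the given involution.\\

\noindent
We show that \eqref{BH_e} is forced by a property of the counts of complex rational curves in~$X$.
Let $\QH(X)$ denote the small quantum cohomology of~$X$ over a Novikov field~$\La$ of
characteristic~2, as in Section~\ref{QH_subs}.
It is a finite-dimensional commutative $\La$-algebra.

\begin{dfn}\label{red_dfn}
The algebra $\QH(X)$ is \sf{reduced} if it has no nonzero nilpotents,
i.e.~if it is a product of fields.
It is \sf{separable} if it remains reduced over an algebraic closure~$\ov\La$ of~$\La$.
\end{dfn}

\noindent
The first property is semi-simplicity in the sense of~\cite{EP}.
Let $(X,\om)$ be semi-positive and $\phi$ be any anti-symplectic involution on~it.
By Theorem~\ref{main_thm}, the following hold.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item If $\QH(X)$ is a field and $X^{\phi}\neq\eset$, then $(X,\phi)$ is a conjugation space.
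\item If $\QH(X)$ is separable and $\phi$ acts trivially on $H^*(X)$, then
$X^{\phi}\neq\eset$ and $(X,\phi)$ is again a conjugation space.
\item If $\QH(X)$ is reduced, then $H^*(X^{\phi})$ is a subquotient ring of $H^{2*}(X)$
with the degrees halved. Thus $X^{\phi}$ has at most one component, and
$b_j(X^{\phi})\le b_{2j}(X)$ for all~$j$.
\end{enumerate}
In the first two cases, the cohomology ring of the real locus does not depend on the involution.
By~\cite{FP}, neither do its Steenrod squares.
In these cases, any $k$ real points also lie on a real rational $J$-holomorphic curve of
Chern number at most~$k(\dim X)/2$ for every real~$J$; see Corollary~\ref{curves_crl}.
Theorem~\ref{gen_thm} makes no assumption on $\QH(X)$.
It bounds $b(X^{\phi})$ from below and bounds the failure of the inequalities
$b_j(X^{\phi})\le b_{2j}(X)$ in terms of the nilradical of $\QH(X)$.\\

\noindent
The hypotheses hold in standard families.
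For a monotone toric manifold, the quantum cohomology over the group ring of $H_2(X;\Z)$ is the
quotient of a Laurent polynomial ring over~$\F$ by linear relations \cite{Bat,Sm}.
It is thus a domain and becomes a field over the fraction field of this group ring.
This coefficient field can be used for every~$\phi$ acting by~$-1$ on $H_2(X;\Z)$.
The quantum cohomology of the Grassmannian of $k$-planes in~$\C^m$ is the coordinate ring
of the scheme of monic degree~$k$ factors of $x^m+q$ \cite{Ber}.
It is separable if $m$ is odd, and so is the quantum cohomology of
every monotone product of such Grassmannians.
When $H^*(X)$ is generated by classes known in advance to be real, such as Chern classes,
the conclusions can often be checked directly.
Our theorems require no such generators.\\

\noindent
The free involutions on the odd-dimensional projective spaces show that the condition
$X^{\phi}\neq\eset$ is needed in the first statement above.
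The characteristic matters as well.
The quadric threefold has semi-simple quantum cohomology over~$\Q$, and every involution acts
trivially on its mod~2 cohomology.
However, both the 3-sphere and the empty set occur as its real loci.\\

\noindent
The geometric input is Theorem~\ref{lift_thm}.
It lifts the Ruan-Tian classes of a fixed real curve of any genus to
$\Z/2\Z$-equivariant cohomology.
It also shows that the restrictions of these lifts to the real locus begin in half the degree,
just as for the class of a real algebraic cycle.
Unlike in~\cite{Z}, the dimension of~$X$ is arbitrary, no real orientation is needed,
and semi-positivity is imposed only on $(X,\om)$ and not on the real spherical classes.
Real marked points are allowed.
The price is that we work modulo~2 and with a fixed domain.\\

\noindent
Several ingredients come from earlier work.
The filtration on $H^*(X^{\phi})$ in Section~\ref{Smith_subs} and its self-duality are due to Kalinin;
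see~\cite{DK}.
The conclusion of the third statement above is the degree-halving property studied in~\cite{KR}
under the name of Kalinin effectivity.
Families of inhomogeneous terms parametrized by spheres are used in~\cite{SW}
to define quantum Steenrod operations.
A Borel construction for anti-symplectic involutions is used in Floer theory
in the proof of the Arnold-Givental conjecture in~\cite{BSWX}.
Our nilpotence argument is modeled on the proof in~\cite{BM} that semi-simple quantum cohomology
in characteristic~0 forces even cohomology classes to be of Hodge type~$(p,p)$.
Theorem~\ref{main_thm} can be seen as a real counterpart of that result.
Floer theory in characteristic~2 has been applied to the standard real loci of toric manifolds
in \cite{Haug,EL}.
It also constrains monotone Lagrangians with nonzero Floer cohomology, notably in
projective spaces \cite{BC,KS}.
Restrictions on real loci from classical Smith theory appear in~\cite{Kim}.
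We do not treat symplectic manifolds that are not semi-positive.\\

\noindent
Section~\ref{TermNot_sec} reviews quantum cohomology and the facts from Smith theory that we need.
The main results are stated in Section~\ref{main_subs}.
The topological ones are deduced from Theorem~\ref{lift_thm} in Section~\ref{alg_subs}.
Section~\ref{strata_subs} states two regularity results,
Propositions~\ref{chain_prp} and~\ref{reg_prp}.
We use them in Section~\ref{lift_subs} to establish Theorem~\ref{lift_thm}
and prove them in Section~\ref{trans_sec}.

\section{Terminology and notation}
\label{TermNot_sec}

\noindent
Throughout, $(X,\om,\phi)$ is a real symplectic $2n$-manifold, $L=X^{\phi}$, and $G=\Z/2\Z$.
We abbreviate $\lr{c_1(TX),B}$ as $c_1(B)$.
We assume that $(X,\om)$ is \sf{semi-positive}: every spherical class~$B$ with $\om(B)>0$ and
$c_1(B)\ge3-n$ satisfies $c_1(B)\ge0$.
This includes all monotone manifolds and all manifolds of real dimension at most~6.\\

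\noindent
A subset of a manifold has \sf{dimension at most}~$d$ if it is covered by the images of countably
many smooth maps from second countable manifolds of dimensions at most~$d$.
A property holds for \sf{generic} parameters if it holds on a countable intersection of
dense open sets.

\subsection{Quantum cohomology}
\label{QH_subs}

\noindent
Let $\cJ_{\om}$ be the space of $\om$-compatible almost complex structures.
Let $\cJ_{\om}^{\phi}\subset\cJ_{\om}$ consist of those with $\phi^*J=-J$.
Fix a compact connected Riemann surface~$\Si$ of genus~$g$ and distinct points
$z_1,\ldots,z_k\in\Si$ with $2g+k\ge3$.
For $J\in\cJ_{\om}$, denote by~$\cN_J$ the space of smooth families~$\nu$ of
antilinear homomorphisms $\nu(z,x)\colon T_z\Si\lra T_xX$.
A \sf{$(J,\nu)$-map} is a solution $u\colon\Si\lra X$ of
$$\dbar_Ju\big|_z=\nu\big(z,u(z)\big).$$
We set
$$\ev(u)=\big(u(z_1),\ldots,u(z_k)\big),\qquad
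d(B)=n(1-g)+c_1(B),\qquad r(B)=nk-d(B).$$
For generic $(J,\nu)$, the map $\ev$ on the space of degree~$B$ $(J,\nu)$-maps is a pseudocycle
of dimension~$2d(B)$. Its homology class does not depend on the choices~\cite{RT}.
We denote the Poincar\'e dual of its mod~2 reduction by
$$\GW_B\in H^{2r(B)}(X^k).$$

\noindent
We use Gromov compactness in the following form \cite{RT,MS}.
Suppose $(J_m,\nu_m)\lra(J,\nu)$ and $u_m$ are $(J_m,\nu_m)$-maps with $\om([u_m])$ bounded.
Then a subsequence has constant degree and converges to a $(J,\nu)$-map~$u$ with finitely many trees
of $J$-holomorphic spheres attached. The total degree is preserved.
The limit of $u_m(z_i)$ either equals $u(z_i)$ or lies on the tree attached at~$z_i$.\\

\noindent
Choose a torsion-free quotient $\Ga$ of $H_2(X;\Z)$ such that
$\om$ and~$c_1$ descend to~$\Ga$ and every class $B+\phi_*B$ maps to~0.
The image of $(\om,c_1)$ is such a quotient for every~$\phi$.
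If $\phi_*=-\id$, we can also take $H_2(X;\Z)$ modulo torsion.
For $\be\in\Ga$, let $\GW_{\be}$ be the sum of the classes $\GW_B$ over all~$B$ lying over~$\be$.
Only finitely many of them are nonzero.\\

\noindent
With $\Si=\P^1$, $k=3$, and $\pi_i\colon X^3\lra X$ denoting the projections, define
\begin{equation}\label{prod_e}
a*_{\be}a'=\pi_{3*}\big(\GW_{\be}\,\pi_1^*a\,\pi_2^*a'\big),\qquad
a*a'=\sum_{\be\in\Ga}(a*_{\be}a')\,q^{\be}.
\end{equation}
The formal sums $\sum\lambda_{\be}q^{\be}$ with $\lambda_{\be}\in\F$ and with finitely many terms
below each level of~$\om$ form a domain.
A \sf{Novikov field}~$\La$ is a subfield of its fraction field that contains all~$q^{\be}$
and the structure constants of~$*$.
We fix one.
For an $\F$-vector space~$V$ and a field~$K\supset\F$, let $V_K=V\otimes_{\F}K$.\\

\noindent
The product~$*$ makes $\QH(X)=H^*(X)_{\La}$ a commutative associative algebra with unit~1.
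The intersection pairing satisfies $\lr{a*a',a''}=\lr{a,a'*a''}$.
For $\Si=\P^1$ and any $k\ge3$,
\begin{equation}\label{comp_e}
\sum_{\be\in\Ga}\big\langle\GW_{\be}\,(a_1\times\cdots\times a_k),[X^k]\big\rangle q^{\be}
=\lr{a_1*\cdots*a_k,1}.
\end{equation}
See \cite{RT}, \cite[Chapter~11]{MS}, and, for finite coefficient fields,~\cite{SW}.

\subsection{Cohomology of involutions}
\label{Smith_subs}

\noindent
The Borel cohomology $H_G^*(X)$ is a module over $H^*_G(\pt)=\F[t]$, where $\deg t=1$.
Let $\cZ\subset H^*(X)$ be the image of the forgetful map $H_G^*(X)\lra H^*(X)$.
Let $\cB\subset\cZ$ be the image of the torsion submodule.
Thus $\cZ$ is a graded subring fixed pointwise by~$\phi^*$, $\cB$ is a graded ideal in it, and
$$\cE\equiv\cZ/\cB$$
is a graded ring.\\

\noindent
By the Localization Theorem~\cite{AP}, the restriction $H_G^*(X)\lra H^*(L)[t]$
becomes an isomorphism after inverting~$t$.
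Let $\rho\colon H_G^*(X)\lra H^*(L)$ be this restriction followed by setting $t=1$.
Define
$$F_p=\rho\big(H_G^p(X)\big),\qquad W^j=\bigoplus_{i\ge j}H^i(L).$$
The first filtration of $H^*(L)$ is increasing and exhaustive, and the second is decreasing.
Both are compatible with the cup product.
We use $\rho$ and~$W^j$ in the same way for~$X^k$ with the diagonal action.\\

\noindent
The normal bundle of~$L$ is isomorphic to~$TL$, and $G$ acts on it by~$-1$.
Its equivariant Euler class at $t=1$ is thus the total Stiefel-Whitney class $w=w(TL)$.
The localization formulas for integration~\cite{AP} read
\begin{equation}\label{loc_e}
\Big(\int_X\wt{a}\Big)\Big|_{t=1}=\int_L\rho(\wt{a})\,w^{-1},\qquad
\rho\big(\pi_{3*}\wt{c}\big)=\pi_{3*}\big(\rho(\wt{c})\,\pi_1^*w^{-1}\pi_2^*w^{-1}\big)
\end{equation}
for $\wt{a}\in H_G^*(X)$ and $\wt{c}\in H_G^*(X^3)$.\\

\noindent
The pair $(X,\phi)$ is a \sf{conjugation space}~\cite{HHP} if $H^{\mathrm{odd}}(X)=0$ and
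there are additive isomorphisms $\ka\colon H^{2j}(X)\lra H^j(L)$ and additive sections
$s\colon H^{2j}(X)\lra H_G^{2j}(X)$ of the forgetful map such that
$$\rho\big(s(a)\big)\in\ka(a)+W^{j+1}\qquad\forall~a\in H^{2j}(X).$$

\noindent
Let
$$h(p,j)=\dim\,(F_p\cap W^j)\big/\big(F_{p-1}\cap W^j+F_p\cap W^{j+1}\big).$$
The following facts are classical~\cite{DK}. We include the short proofs.

\begin{lmm}\label{Smith_lmm}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{perp_it} $\cB$ is the orthogonal complement of~$\cZ$ under the intersection pairing.
\item\label{gr_it} The map $\rho$ induces isomorphisms $\cE^p\approx F_p/F_{p-1}$. Thus,
$$\dim\cE^p=\sum_jh(p,j),\qquad b_j(L)=\sum_ph(p,j),\qquad b(L)=\dim\cE.$$
\item\label{dual_it} $h(p,j)=h(2n-p,n-j)$ for all $p,j$.
\end{enumerate}
\end{lmm}

\begin{proof}
The Gysin sequence
$$\cdots\lra H_G^{p-1}(X)\stackrel{t}{\lra}H_G^p(X)\lra H^p(X)\lra H_G^p(X)
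\stackrel{t}{\lra}\cdots$$
identifies $\cZ$ with $H_G^*(X)/tH_G^*(X)$.
The graded module $H_G^*(X)$ is thus finitely generated.
It is the sum of a free module of some rank~$\ell$ and of $\ell'$ nonzero cyclic torsion modules.
It follows that $\dim\cZ=\ell+\ell'$, $\dim\cB=\ell'$, and $b(X)=\ell+2\ell'$.
Equivariant integration is $\F[t]$-linear and so vanishes on the torsion.
Thus $\cB\perp\cZ$, and \ref{perp_it} follows from the dimensions.

The kernel of~$\rho$ on $H_G^p(X)$ consists of the torsion elements, and
$F_{p-1}=\rho(tH_G^{p-1}(X))$. This gives~\ref{gr_it}.

The pairing $(y,y')=\int_Lyy'w^{-1}$ on $H^*(L)$ is perfect, and $(W^j)^{\perp}=W^{n-j+1}$.
By~\eqref{loc_e}, $F_p\perp F_{2n-1-p}$.
By~\ref{perp_it}, $\dim\cE^p=\dim\cE^{2n-p}$.
Thus $F_p^{\perp}=F_{2n-1-p}$ and
$$\dim(F_p\cap W^j)=b(L)-\dim F_{2n-1-p}-\dim W^{n-j+1}
+\dim\big(F_{2n-1-p}\cap W^{n-j+1}\big).$$
Taking the differences in~$p$ and in~$j$, we obtain~\ref{dual_it}.
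\end{proof}

\section{Equivariant Ruan-Tian classes}
\label{RT_sec}

\subsection{Main statements}
\label{main_subs}

\begin{thm}\label{main_thm}
Let $(X,\om,\phi)$ be a real symplectic manifold with $(X,\om)$ semi-positive.
Suppose $\QH(X)$ is reduced.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{half_it} The ring $\cE$ vanishes in odd degrees, and there is a ring isomorphism
$\ka\colon\cE\lra H^*(X^{\phi})$ that takes $\cE^{2j}$ onto $H^j(X^{\phi})$.
In particular, $b_j(X^{\phi})\le b_{2j}(X)$ for all~$j$,
and $X^{\phi}$ is connected or empty.
\item\label{idem_it} There is an idempotent $e\in\QH(X)$ such that $\phi^*$ is the identity on
$e*\QH(X)$ and
$$b(X^{\phi})=\dim_{\La}e*\QH(X).$$
If $\QH(X)$ is separable, this number is the dimension of
$\ker(1+\phi^*)/\mathrm{im}(1+\phi^*)$, where $\phi^*$ acts on $H^*(X)$.
\item\label{conj_it} If $\QH(X)$ is a field and $X^{\phi}\neq\eset$, or if
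$\QH(X)$ is separable and $\phi^*=\id$ on $H^*(X)$, then $(X,\phi)$ is a conjugation space.
\end{enumerate}
\end{thm}

\begin{thm}\label{gen_thm}
Let $(X,\om,\phi)$ be a real symplectic manifold with $(X,\om)$ semi-positive.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{lower_it} The number $b(X^{\phi})$ is at least the number of
odd-dimensional local factors of $\QH(X)\otimes_{\La}\ov\La$ that are preserved by~$\phi^*$.
\item\label{upper_it} With $\Nil$ denoting the nilradical,
$$\sum_j\max\big(0,\,b_j(X^{\phi})-b_{2j}(X)\big)\le2\dim_{\La}\Nil\big(\QH(X)\big).$$
\end{enumerate}
\end{thm}

\begin{crl}\label{curves_crl}
Suppose one of the two hypotheses of Theorem~\ref{main_thm}\ref{conj_it} holds and $k\ge2$.
For every $J\in\cJ_{\om}^{\phi}$ and all $p_1,\ldots,p_k\in X^{\phi}$, there is a
real genus~0 stable $J$-holomorphic map of Chern number at most~$nk$
that takes $k$ real marked points to $p_1,\ldots,p_k$.
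\end{crl}

\noindent
Let $\si$ be an anti-holomorphic involution on~$\Si$ that permutes the marked points, with
$\si(z_i)=z_{\si(i)}$.
We let $G$ act on~$X^k$ by
\begin{equation}\label{act_e}
(x_1,\ldots,x_k)\lra\big(\phi(x_{\si(1)}),\ldots,\phi(x_{\si(k)})\big).
\end{equation}
The marked points are \sf{real} if they are fixed by~$\si$.
In this case \eqref{act_e} is the diagonal action, and its fixed locus is~$L^k$.

\begin{thm}\label{lift_thm}
Let $(X,\om,\phi)$ be a real symplectic manifold with $(X,\om)$ semi-positive.
For all $(\Si,\si,z_1,\ldots,z_k)$ as above and $\be\in\Ga$, the class $\GW_{\be}$ is the image of a class
$$\wh\GW_{\be}\in H_G^{2r(\be)}(X^k).$$
If all marked points are real, this class can be chosen so that
\begin{equation}\label{weight_e}
\rho\big(\wh\GW_{\be}\big)\in W^{r(\be)}\subset H^*(L^k).
\end{equation}
\end{thm}

\begin{rmk}
We neither claim nor need that $\wh\GW_{\be}$ is independent of the choices in its construction.
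For conjugation spaces it is determined by~\eqref{weight_e}, as shown at the end of
Section~\ref{lift_subs}.
\end{rmk}

\subsection{Proofs of Theorems~\ref{main_thm} and~\ref{gen_thm}}
\label{alg_subs}

\noindent
In this section we assume Theorem~\ref{lift_thm}.
For $\de\in\Z$, let $\cE_{\de}\subset\cE$ be the sum of the images of the maps
$$F_p\cap W^j\lra F_p/F_{p-1}=\cE^p \qquad\hbox{with}\quad 2j-p\ge\de.$$
Thus,
\begin{equation}\label{E1_e}
\dim\cE_1=\sum_{2j>p}h(p,j),\qquad \cE_{\de}=0\quad\forall~\de>2n.
\end{equation}

\begin{prp}\label{alg_prp}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{sub_it} The map $\phi^*$ is an automorphism of $\QH(X)$.
The subspace $\cZ_{\La}$ is a unital subalgebra of $\QH(X)$, and $\cB_{\La}$ is an ideal
in~$\cZ_{\La}$.
\item\label{norm_it} $a*\phi^*a\in\cZ_{\ov\La}$ for all $a\in H^*(X)_{\ov\La}$.
\item\label{nil_it} Every element of $(\cE_1)_{\La}$ is nilpotent in the quotient algebra
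$\cE_{\La}=\cZ_{\La}/\cB_{\La}$.
\end{enumerate}
\end{prp}

\begin{proof}
(1) Apply Theorem~\ref{lift_thm} to $\P^1$ with the standard conjugation and three real
marked points.
Since $\GW_{\be}$ has an equivariant lift, it is invariant under the diagonal action.
This gives the first claim. The formula
$$\wt{a}\star_{\be}\wt{a}'=\pi_{3*}\big(\wh\GW_{\be}\,\pi_1^*\wt{a}\,\pi_2^*\wt{a}'\big)$$
defines an $\F[t]$-bilinear operation on $H_G^*(X)$ lifting~$*_{\be}$.
Thus $\cZ*_{\be}\cZ\subset\cZ$ and $\cZ*_{\be}\cB\subset\cB$ for every~$\be$.
The remaining claims follow.

(2) Now take the marked points to be $\sqrt{-1}$, $-\sqrt{-1}$, and~$\infty$.
The class $\GW_{\be}$ is unchanged, since any two triples of points on~$\P^1$ are isomorphic.
The action~\eqref{act_e} on the first two factors is
$(x_1,x_2)\lra(\phi(x_2),\phi(x_1))$.
It is conjugate by $\id\times\phi$ to the interchange of the factors.
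For homogeneous $a,a'\in H^*(X)$, the classes
$$a\times\phi^*a \qquad\hbox{and}\qquad a\times\phi^*a'+a'\times\phi^*a$$
therefore lift to $H^*_G(X^2)$, by Steenrod's external square and by the transfer, respectively.
Multiplying these lifts by $\wh\GW_{\be}$ and applying~$\pi_{3*}$, we find that
$$a*_{\be}\phi^*a\in\cZ,\qquad a*_{\be}\phi^*a'+a'*_{\be}\phi^*a\in\cZ.$$
The claim follows by expanding an element of $H^*(X)_{\ov\La}$ in a homogeneous basis of $H^*(X)$.

(3) We return to three real marked points, so that $r(\be)=2n-c_1(\be)$.
Suppose $\wt{a}$ and~$\wt{a}'$ have degrees $p$ and~$p'$, with
$\rho(\wt{a})\in W^j$ and $\rho(\wt{a}')\in W^{j'}$.
The class $\wt{a}\star_{\be}\wt{a}'$ has degree $p+p'-2c_1(\be)$.
The map $\pi_{3*}$ on $H^*(L^3)$ lowers degrees by~$2n$.
By \eqref{loc_e} and~\eqref{weight_e},
$$\rho\big(\wt{a}\star_{\be}\wt{a}'\big)\in F_{p+p'-2c_1(\be)}\cap W^{j+j'-c_1(\be)}.$$
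Thus $\cE_{\de}*_{\be}\cE_{\de'}\subset\cE_{\de+\de'}$ for every~$\be$.
The claim now follows from the second statement in~\eqref{E1_e}.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{gen_thm}}}}]
(1) Let $A=\QH(X)\otimes_{\La}\ov\La$ and let $e\in A$ be a primitive idempotent fixed by~$\phi^*$.
By Proposition~\ref{alg_prp}\ref{norm_it}, $e=e*\phi^*e$ lies in $\cZ_{\ov\La}$.
The splitting $A=e*A\oplus(1-e)*A$ is orthogonal and restricts to splittings of
$\cZ_{\ov\La}$ and~$\cB_{\ov\La}$.
By Lemma~\ref{Smith_lmm}\ref{perp_it}, $e*\cB_{\ov\La}$ is the orthogonal complement of
$e*\cZ_{\ov\La}$ in~$e*A$. Thus,
$$\dim e*\cE_{\ov\La}=2\dim e*\cZ_{\ov\La}-\dim e*A.$$
This number is nonzero if $\dim e*A$ is odd.
Distinct such idempotents give independent factors of $\cE_{\ov\La}$,
which has dimension~$b(L)$.

(2) We have $h(2j,j)\le\dim\cE^{2j}\le b_{2j}(X)$.
By Lemma~\ref{Smith_lmm} and~\eqref{E1_e}, the left-hand side of the claimed inequality is thus at most
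\begin{equation}\label{off_e}
\sum_{p\neq2j}h(p,j)=2\dim\cE_1\le2\dim_{\La}\Nil(\cE_{\La}).
\end{equation}
The last inequality holds by Proposition~\ref{alg_prp}\ref{nil_it}.
The algebra $\cZ_{\La}/\Nil(\cZ_{\La})$ is a product of fields, and so all of its quotients are reduced.
Thus $\Nil(\cE_{\La})$ is the image of $\Nil(\cZ_{\La})\subset\Nil(\QH(X))$.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{main_thm}}}}]
(1) The subalgebra $\cZ_{\La}$ is reduced and finite-dimensional, and so it is a product of fields.
Its ideal $\cB_{\La}$ thus equals $(1-e)*\cZ_{\La}$ for an idempotent $e\in\cZ_{\La}$.
The algebra $\cE_{\La}\approx e*\cZ_{\La}$ is reduced.
By~\eqref{off_e}, $h(p,j)=0$ unless $p=2j$.
It follows that $\cE^{\mathrm{odd}}=0$ and that the two projections
$$\cE^{2j}=F_{2j}/F_{2j-1}\longleftarrow V^j\equiv F_{2j}\cap W^j\lra W^j/W^{j+1}=H^j(L)$$
are isomorphisms. They define~$\ka$.
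Since $V^j\cdot V^{j'}\subset V^{j+j'}$ under the cup product, $\ka$ is a ring isomorphism.

(2) An element of $e*\QH(X)$ orthogonal to $e*\cZ_{\La}$ is orthogonal to all of~$\cZ_{\La}$.
It therefore lies in $\cB_{\La}\cap e*\QH(X)=\{0\}$.
The pairing on $e*\QH(X)$ is perfect, and so $e*\cZ_{\La}=e*\QH(X)$.
This gives the first claim, because $\phi^*$ fixes $\cZ$ pointwise and $b(L)=\dim\cE$.

If $\QH(X)$ is separable, the primitive idempotents form a basis over~$\ov\La$ that is
permuted by~$\phi^*$.
The number~$f$ of the fixed ones is the dimension of $\ker(1+\phi^*)/\mathrm{im}(1+\phi^*)$.
The first claim gives $b(L)\le f$, and Theorem~\ref{gen_thm}\ref{lower_it} gives $b(L)\ge f$.

(3) By (2), either hypothesis implies that $e=1$.
Thus $\cZ=H^*(X)$ and $\cB=0$, and so $H_G^*(X)$ is free and $\rho$ is injective in each degree.
Each $a\in H^{2j}(X)=\cE^{2j}$ then has a unique lift $s(a)$ with $\rho(s(a))\in V^j$.
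The maps $\ka$ and~$s$ have the required properties.
\end{proof}

\subsection{Strata of spheres and of perturbed maps}
\label{strata_subs}

\noindent
Let $J\in\cJ_{\om}^{\phi}$.
By a \sf{sphere} we mean the image~$C$ of a nonconstant $J$-holomorphic map $\P^1\lra X$ that is
\sf{simple}, i.e.~not multiply covered.
We write $c_1(C)$ for the Chern number of this map.
Let $S_0\subset X$ be the union of the spheres with $c_1(C)=0$.
A \sf{chain} from $p$ to~$p'$ is a sequence $C_1,\ldots,C_m$ of spheres together with points
$p=x_0,x_1,\ldots,x_m=p'$ such that $x_{j-1},x_j\in C_j$.
For $c\in\Z^{\ge0}$, let $R_c\subset X\times X$ be the set of pairs of distinct points
joined by a chain with $\sum_jc_1(C_j)\le c$.

\begin{prp}\label{chain_prp}
For generic $J\in\cJ_{\om}^{\phi}$, every sphere $C$ satisfies $c_1(C)\ge0$,
the set $S_0$ has dimension at most $2n-4$, and
$$\dim R_c\le2n+2c-2,\quad \dim R_c\cap(X\times L)\le n+2c,\quad
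\dim R_c\cap(L\times L)\le n+c-1$$
for all $c\ge0$.
The last two sets are viewed as subsets of $X\times L$ and $L\times L$, respectively.
\end{prp}

\noindent
For a map $u\colon\Si\lra X$ and $\nu\in\cN_J$, let
$$u^{\dag}=\phi\circ u\circ\si,\qquad
\nu^{\dag}(z,x)=d\phi\circ\nu\big(\si(z),\phi(x)\big)\circ d\si.$$
If $u$ is a degree~$B$ $(J,\nu)$-map, then $u^{\dag}$ is a degree $-\phi_*B$ $(J,\nu^{\dag})$-map.
We call $u$ and~$\nu$ \sf{real} if $u^{\dag}=u$ and $\nu^{\dag}=\nu$, respectively.
For a real~$\nu$, let $\fM_B^{\R}(\nu)$ and $\fM_B^{\C}(\nu)$ be the spaces of
real and of non-real degree~$B$ $(J,\nu)$-maps.\\

\noindent
An \sf{equivariant family} is a smooth family $\boldsymbol\nu=(\nu_v)_{v\in S^N}$ in~$\cN_J$ such that
$\nu_{-v}=\nu_v^{\dag}$.
Let $\fM_B(\boldsymbol\nu)$ be the space of pairs $(v,u)$, where $v\in S^N$ and
$u$ is a degree~$B$ $(J,\nu_v)$-map.

\begin{prp}\label{reg_prp}
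Fix $J\in\cJ_{\om}^{\phi}$, $N\in\Z^+$, and countably many smooth maps from manifolds to
$X^k$, $X$, and~$L^k$.
The following spaces are cut out transversely for every~$B$, and the following maps are transverse
to the given maps with the same target.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{fam_it} For a generic equivariant family: the space
$\fM_B(\boldsymbol\nu)$, of dimension $N+2d(B)$, and the maps
$$\ev\colon\fM_B(\boldsymbol\nu)\lra X^k\qquad\hbox{and}\qquad
\fM_B(\boldsymbol\nu)\times\Si\lra X,~~(v,u,z)\lra u(z).$$
\item\label{real_it} For a generic real $\nu$, if all marked points are real: the spaces
$\fM_B^{\R}(\nu)$ and $\fM_B^{\C}(\nu)$, of dimensions $d(B)$ and $2d(B)$, and the maps
$$\ev\colon\fM_B^{\R}(\nu)\lra L^k\qquad\hbox{and}\qquad \ev\colon\fM_B^{\C}(\nu)\lra X^k.$$
\end{enumerate}
\end{prp}

\subsection{Proofs of Theorem~\ref{lift_thm} and Corollary~\ref{curves_crl}}
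\label{lift_subs}

\noindent
Fix $J$ as in Proposition~\ref{chain_prp} and smooth maps covering the sets listed there.
We apply Proposition~\ref{reg_prp} to the maps covering~$S_0$ and to all $k$-fold products of the
first components of the other covering maps, of $\id_X$, of $\id_L$, and of the inclusion $L\lra X$.
Fix $\be\in\Ga$ and write $d=d(\be)$ and $r=r(\be)$.
We can assume that $0\le r\le nk$, since otherwise the zero class has the required properties.\\

\noindent
Consider a Gromov limit of maps with degrees over~$\be$.
Let $u$ be its component with domain~$\Si$, $B$ be the degree of~$u$, and
$(p_1,\ldots,p_k)$ be the limit of the values of~$\ev$.
Let $I$ be the set of the indices~$i$ with $p_i\neq u(z_i)$.
For $i\in I$, the tree attached at~$z_i$ contains a chain from $u(z_i)$ to~$p_i$.
All spheres have nonnegative Chern numbers.
Thus there are $m_i\in\Z^{\ge0}$ such that
\begin{equation}\label{limit_e}
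\big(u(z_i),p_i\big)\in R_{m_i}\quad\forall~i\in I,\qquad
d(B)+\sum_{i\in I}m_i\le d,\qquad \om(B)\le\om(\be).
\end{equation}
The chains at different marked points may share spheres.
This does not affect the counts below, which use only the product of the sets~$R_{m_i}$.\\

\noindent
{\bf Construction of the lift.}
Fix $N>2nk$ and a generic equivariant family~$\boldsymbol\nu$.
Let $\fM$ be the union of the spaces $\fM_B(\boldsymbol\nu)$ over the classes~$B$ lying over~$\be$.
The group~$G$ acts freely on~$\fM$ by $(v,u)\lra(-v,u^{\dag})$.
The map $(v,u)\lra(v,\ev(u))$ descends to a map
\begin{equation}\label{pseudo_e}
\fM/G\lra Y\equiv(S^N\times X^k)/G
\end{equation}
of codimension~$2r$.
We claim that the set of limits of the images of the sequences leaving every compact subset
of~$\fM/G$ has dimension at most $N+2d-2$.
Each such limit comes from a Gromov limit with at least one nonconstant bubble.
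There are three cases.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item If $I\neq\eset$, then \eqref{limit_e} and Propositions~\ref{chain_prp}
and~\ref{reg_prp}\ref{fam_it} bound the dimension by
$$N+2d(B)+\sum_{i\in I}(2m_i-2)\le N+2d-2.$$
\item If $I=\eset$ and $d(B)<d$, the dimension is at most $N+2d(B)\le N+2d-2$.
\item If $I=\eset$ and $d(B)=d$, then all bubbles have Chern number~0.
Thus $u(\Si)$ meets~$S_0$, and the dimension is at most $N+2d+2-4$.
\end{enumerate}

\noindent
The map~\eqref{pseudo_e} is therefore an unoriented pseudocycle.
It defines a class in $H^{2r}(Y)$ in the usual way \cite[Section~6.5]{MS}.
Namely, consider the smooth singular simplices which, along with their faces, are transverse to~\eqref{pseudo_e}
and to the maps covering its limit set. These simplices compute the homology of~$Y$.
The mod~2 count of intersections with~\eqref{pseudo_e} is a $2r$-cochain on them.
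It is a cocycle because the $(2r+1)$-simplices miss the limit set.
Since $N>2r$, its class is an element $\wh\GW_{\be}$ of $H_G^{2r}(X^k)=H^{2r}(Y)$.\\

\noindent
We next identify its restriction to a fiber.
Take $v\in S^N$ to be a regular value of the projections from~$\fM$ and from all strata above.
Let $\al$ be a generic $2r$-cycle in the fiber~$X^k$ over~$v$.
Only finitely many $(J,\nu_v)$-maps of degrees over~$\be$ have $\ev(u)$ on~$\al$.
They are regular and transverse to~$\al$, and no Gromov limit with bubbles evaluates on~$\al$.
By Gromov compactness and the Implicit Function Theorem, their number does not change under small
perturbations of $(J,\nu_v)$ and~$\al$.
We can perturb $(J,\nu_v)$ to a pair that is generic in the sense of Section~\ref{QH_subs}.
This number modulo~2 is thus $\lr{\GW_{\be},\al}$, and so $\wh\GW_{\be}$ is a lift of~$\GW_{\be}$.\\

\noindent
{\bf The restriction to the real locus.}
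Suppose now that all marked points are real, and fix a generic real $\nu\in\cN_J$.
Let $K\subset L^k$ be the set of tuples $(p_1,\ldots,p_k)\in L^k$ that satisfy~\eqref{limit_e}
for some $(J,\nu)$-map~$u$ and some~$m_i$.
We estimate its dimension with Propositions~\ref{chain_prp} and~\ref{reg_prp}\ref{real_it}.\\

\noindent
If $u$ is real, then $u(z_i)\in L$ for all~$i$.
The corresponding part of~$K$ has dimension at most
\begin{equation}\label{Kreal_e}
d(B)+\sum_{i\in I}\big((n+m_i-1)-n\big)\le d-|I|.
\end{equation}
If $u$ is not real, the corresponding part has dimension at most
\begin{equation}\label{Kcx_e}
2d(B)+\sum_{i\in I}\big((n+2m_i)-2n\big)+\sum_{i\notin I}(n-2n)\le2d-nk=d-r.
\end{equation}
Thus $K$ has dimension at most $d=nk-r$.
Each group $H_j(L^k)$ with $j<r$ therefore has a basis represented by cycles disjoint from~$K$.
Let $P\subset L^k-K$ be a compact set containing these cycles.\\

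\noindent
Choose the generic equivariant family~$\boldsymbol\nu$ above close to the constant family~$\nu$.
If it is close enough, the closure of the image of~\eqref{pseudo_e} misses $\R\P^N\times P$.
Otherwise, there would be a sequence of $(J,\nu_m)$-maps with $\nu_m\lra\nu$, with degrees over~$\be$,
and with evaluations converging to a point of~$P$.
By~\eqref{limit_e}, this point would lie in~$K$.\\

\noindent
Write the restriction of $\wh\GW_{\be}$ to $\R\P^N\times L^k$ as $\sum_j\Om_jt^{2r-j}$ with
$\Om_j\in H^j(L^k)$.
For every $j$-cycle $\al$ in~$P$ with $j\le 2r$,
\begin{equation}\label{vanish_e}
\lr{\Om_j,\al}=\big\langle\wh\GW_{\be},[\R\P^{2r-j}]\times\al\big\rangle=0.
\end{equation}
Thus $\Om_j=0$ for $j<r$. This is~\eqref{weight_e} and completes the proof of Theorem~\ref{lift_thm}.

\begin{proof}[{\bf{\emph{Proof of Corollary~\ref{curves_crl}}}}]
The class of a point is not nilpotent in the reduced algebra $\QH(X)$.
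Take $\Si=\P^1$ with $k+2$ real marked points.
By~\eqref{comp_e}, there are $\be\in\Ga$ and~$j$ such that $\GW_{\be}$ has a nonzero
K\"unneth component in
$$H^0(X)^{\otimes k}\otimes H^{2j}(X)\otimes H^{2n}(X).$$
Thus $r=j+n>0$ and $c_1(\be)=nk-j\le nk$.

The products of the classes $s(a)$, with $a$ in a homogeneous basis of $H^*(X)$, form an
$\F[t]$-basis of $H_G^*(X^{k+2})$.
The lowest-degree terms of their images under~$\rho$ form a basis of $H^*(L^{k+2})$.
A lift satisfying~\eqref{weight_e} therefore involves only the basis elements of degree exactly~$2r$.
It follows that this lift is unique and that $\Om_r=\ka^{\otimes(k+2)}(\GW_{\be})$.
In particular, $\Om_r$ is nonzero on a cycle
$$\{p_1\}\times\cdots\times\{p_k\}\times\al'\times L$$
for some $j$-cycle $\al'$ in~$L$.

Take generic $J'\in\cJ_{\om}^{\phi}$ near~$J$, a small generic real~$\nu$, and a generic small
perturbation~$\al$ of this cycle.
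If $\al$ missed the set~$K$ for $(J',\nu)$, we could include it in~$P$. This would contradict~\eqref{vanish_e}.
By \eqref{Kreal_e}, \eqref{Kcx_e}, and $r>0$, the cycle $\al$ can meet~$K$ only at tuples $\ev(u)$
with $u$ real, $c_1([u])=c_1(\be)$, and $\om([u])\le\om(\be)$.
We now let $J'\lra J$ and $\nu\lra0$ and let the perturbation of the cycle tend to~0.
The claim follows from Gromov compactness for real maps~\cite{Liu}.
\end{proof}

\section{Transversality}
\label{trans_sec}

\noindent
Each statement below is obtained by showing that a universal moduli space is cut out transversely
and that its evaluation map is a submersion.
The passage to generic smooth parameters is then made by the Sard-Smale Theorem and
Taubes' argument, as in \cite[Section~3.2]{MS} and \cite[Section~4.2]{Z}.
We use the Sobolev completions of these references.

\subsection{Chains of spheres}
\label{chain_subs}

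\noindent
A sphere $C$ is \sf{real} if $\phi(C)=C$.
A simple parametrization~$f$ of a real sphere satisfies $\phi\circ f=f\circ\si_f$ for a unique
anti-holomorphic involution~$\si_f$ on~$\P^1$.
We call a marked point on the domain of~$f$ \sf{real} if $C$ is real and the point is fixed by~$\si_f$.
All other marked points are \sf{non-real}.
The evaluation at a real marked point is viewed as a map to~$L$, and
the evaluation at a non-real one as a map to~$X$.

\begin{lmm}\label{univ_lmm}
Consider the tuples $(J,(f_j,a_j,b_j)_{j=1,\ldots,m})$, where $J\in\cJ_{\om}^{\phi}$,
each $f_j$ is a simple $J$-holomorphic parametrization of a sphere~$C_j$, and
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item the sets $C_j\cup\phi(C_j)$ are pairwise distinct,
\item $a_j,b_j\in\P^1$ are distinct, and $b_j\neq\si_{f_j}(a_j)$ if $C_j$ is real.
\end{enumerate}
Fix the degrees, the set of real spheres, their involutions, and the set of real marked points.
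The resulting universal moduli space is cut out transversely, with real maps being deformed through real maps.
The evaluation at the $2m$ marked points is a submersion on it.
\end{lmm}

\begin{proof}
The argument is that of \cite[Lemmas~4.1 and~4.2]{Z}.
Let $D_j$ be the linearized Cauchy-Riemann operator at~$f_j$.
If $C_j$ is real, we restrict it to the real sections and the real $(0,1)$-forms.
By the second condition above, such sections can take any allowed values at $a_j$ and~$b_j$.
It is thus sufficient to show that the map
$$(A,\xi_1,\ldots,\xi_m)\lra
\Big(D_j\xi_j+\tfrac12A\circ df_j\circ\mathfrak j\Big)_{j=1,\ldots,m}$$
is onto. Here $A\in T_J\cJ_{\om}^{\phi}$, $\xi_j(a_j)=0=\xi_j(b_j)$, and
$\mathfrak j$ is the complex structure on~$\P^1$.
The image is closed and of finite codimension.
Suppose $(\eta_1,\ldots,\eta_m)$ annihilates it and $\eta_j\neq0$.
Since $\eta_j$ solves the adjoint equation away from finitely many points,
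it does not vanish on any nonempty open set.

Distinct spheres meet in finitely many points.
An injective point of a real~$f_j$ is mapped to~$L$ only if it is fixed by~$\si_{f_j}$.
We can thus find an injective point~$z$ of~$f_j$ with $\eta_j(z)\neq0$ such that $f_j(z)$ lies
neither on~$L$ nor on $C_l\cup\phi(C_l)$ for $l\neq j$.
If $C_j$ is not real, we also require that $f_j(z)\notin\phi(C_j)$.
Let $U$ be a small neighborhood of $f_j(z)$ that is disjoint from these sets and from~$\phi(U)$.
By the proof of \cite[Proposition~3.2.1]{MS}, there is $A'\in T_J\cJ_{\om}$ supported in~$U$
such that $A'\circ df_j\circ\mathfrak j$ pairs nontrivially with~$\eta_j$.
The variation $A=A'-\phi^*A'$ lies in $T_J\cJ_{\om}^{\phi}$ and vanishes along~$C_l$ for $l\neq j$.
The set $\phi(U)$ contributes nothing to the pairing if $C_j$ is not real.
It contributes the same amount as~$U$ if $C_j$ is real.
This is a contradiction.
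\end{proof}

\begin{proof}[{\bf{\emph{Proof of Proposition~\ref{chain_prp}}}}]
By Lemma~\ref{univ_lmm}, for generic $J\in\cJ_{\om}^{\phi}$ the spheres of Chern number~$c$
form manifolds of dimension $n-3+c$ if they are real and $2(n-3+c)$ if they are not.
Thus every sphere satisfies
\begin{equation}\label{c1_e}
c_1(C)\ge3-n,
\end{equation}
and so $c_1(C)\ge0$ by semi-positivity.
The set $S_0$ is empty if $n<3$.
Otherwise, its dimension is at most $\max(n-1,2n-4)=2n-4$.

Let $(p,p')\in R_c$.
The pairs with $p'=\phi(p)$ form a set of dimension at most~$2n$, and at most $2n-4$ if $c=0$.
They do not lie in $X\times L$ or in $L\times X$, because $p\neq p'$.
They satisfy all three bounds, and so we can assume that $p'\neq\phi(p)$.

Among the chains with $\sum_jc_1(C_j)\le c$ from~$p$ to either $p'$ or~$\phi(p')$,
choose one with the fewest spheres.
Then
$$x_j\notin\big\{x_{j-1},\phi(x_{j-1})\big\}\quad\forall~j,\qquad
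C_l\notin\big\{C_j,\phi(C_j)\big\}\quad\forall~j<l.$$
Indeed, otherwise we could delete $C_j$ in the first case and $C_{j+1},\ldots,C_l$ in the second,
and apply~$\phi$ to the rest of the chain if necessary.
This would not increase the total Chern number.
Replacing $p'$ by~$\phi(p')$ does not affect any dimension.
It is thus sufficient to bound the dimensions of the spaces of such minimal chains.

Choose simple parametrizations~$f_j$ of~$C_j$ and points $a_j,b_j$ with $f_j(a_j)=x_{j-1}$ and
$f_j(b_j)=x_j$. These data satisfy the conditions of Lemma~\ref{univ_lmm}.
We treat the initial point~$x_0$ as an additional marked point~$b_0$.
It is real if we require that $x_0\in L$, and non-real if we let it range over~$X$.
Write $n_j=c_1(C_j)$. Let $e_j\in\{0,1,2\}$ be the number of non-real points among $a_j,b_j$.
Modulo reparametrization, the triples $(f_j,a_j,b_j)$ form a manifold of dimension
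$$2n-2+2n_j\quad\hbox{if $C_j$ is not real},\qquad n-1+n_j+e_j\quad\hbox{if $C_j$ is real}.$$
The condition that the evaluations at $b_{j-1}$ and~$a_j$ agree has codimension~$n$ if both points are real.
It has codimension~$2n$ otherwise.
By Lemma~\ref{univ_lmm}, all these conditions are transverse for generic~$J$.
They remain so if we add the condition $f_m(b_m)\in L$ for a non-real~$b_m$, which has codimension~$n$.
Thus the $j$-th sphere adds
\begin{equation}\label{incr_e}
\De_j=\begin{cases}
2n_j-2,&\hbox{if $C_j$ is not real};\\
n_j-1+e_j,&\hbox{if $b_{j-1}$ and $a_j$ are both real};\\
n_j-1+e_j-n,&\hbox{otherwise};
\end{cases}
\end{equation}
to the dimension. In the middle case $e_j\le1$.
Thus $\De_j\le n_j$ for every real sphere, and $\De_j\le2n_j$ for every sphere.

If $x_0$ ranges over~$X$, the middle case does not occur for $j=1$.
By~\eqref{c1_e}, $n_1+1-n\le2n_1-2$, and so $\De_1\le2n_1-2$.
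The total dimension is then at most $2n+2c-2$, which is the first bound.
If $x_0$ ranges over~$L$, the total dimension is at most $n+2c$.
Since $R_c$ is symmetric, this is the second bound.

Finally, suppose that $x_0,x_m\in L$.
If all marked points are real, the dimension is $n+\sum_j(n_j-1)\le n+c-1$.
Otherwise, consider the last non-real point in the list $a_1,b_1,\ldots,a_m,b_m$.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item If it is $b_m$, the condition $x_m\in L$ lowers the dimension by~$n$.
\item If it is $b_j$ with $j<m$, then $C_{j+1}$ is real and $\De_{j+1}\le n_{j+1}-n$ by~\eqref{incr_e}.
\item If it is $a_j$, then $C_j$ is real and $\De_j=n_j-n$ by~\eqref{incr_e}.
\end{enumerate}
In each case, the dimension is at most
$$\sum_{C_j~\mathrm{real}}n_j+\sum_{C_j~\mathrm{not~real}}(2n_j-2).$$
If all spheres are real, this is at most $c\le n+c-1$.
If not, it is at most $2c-2$.
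The pairs $(x_0,x_m)$ also lie in the $2n$-manifold $L\times L$.
Since $\min(2n,2c-2)\le n+c-1$, the third bound follows.
\end{proof}

\subsection{Inhomogeneous terms}
\label{inhom_subs}

\begin{proof}[{\bf{\emph{Proof of Proposition~\ref{reg_prp}}}}]
Let $u$ be a solution and $D_u$ be the linearization of $\dbar_J-\nu$ at~$u$.
It is a Fredholm operator of index $2d(B)$.
If $u$ and~$\nu$ are real, its restriction to the real sections has index~$d(B)$;
see \cite[Section~4.2]{Z}.
Let $T\subset\Si$ be a finite set.
It is sufficient to show that the allowed variations of the inhomogeneous term, restricted to the graph of~$u$,
span the cokernel of~$D_u$ on the sections vanishing along~$T$.
The universal moduli space is then cut out transversely, and the evaluation at the points of~$T$ is a submersion.

(1) Since $v\neq-v$, every variation of~$\nu_v$ extends to a variation of the equivariant family.
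The graph of~$u$ is embedded in $\Si\times X$.
Thus every smooth $(0,1)$-form with values in $u^*TX$ is the restriction of such a variation.

(2) Suppose $u$ is real. Every smooth real $(0,1)$-form along~$u$ extends to an element $\nu'$ of~$\cN_J$.
It then also extends to the real element $(\nu'+\nu'^{\dag})/2$.
The real sections take arbitrary values in~$TL$ at the real marked points.

Suppose $u$ is not real. There is then a point $z\in\Si-T$ with $u(z)\neq u^{\dag}(z)$,
i.e.~the point $(\si(z),\phi(u(z)))$ is not on the graph of~$u$.
If $\nu'$ is supported near $(z,u(z))$, then $\nu'^{\dag}$ vanishes along this graph.
The real variations $\nu'+\nu'^{\dag}$ thus produce all $(0,1)$-forms supported near~$z$.
An element of the cokernel annihilating them vanishes near~$z$.
It is therefore zero by unique continuation.
\end{proof}

\end{document}
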